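\documentclass[10pt,twoside]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,a4wide}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\sL}{\mathscr L}
\newcommand{\sF}{\mathscr F}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bv}{\mathbf v}
\newcommand{\bz}{\mathbf z}
\newcommand{\bk}{\mathbf k}
\newcommand{\br}{\mathbf r}
\newcommand{\Sp}{\Sigma_p}
\newcommand{\Sb}{\bar\Sigma_p}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ev}{ev}
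\DeclareMathOperator{\Nm}{Nm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thmi}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{num}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}

\title{The Coates--Wiles theorem over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an abelian variety with complex multiplication over an arbitrary number field has finitely many rational points when its $L$-function does not vanish at $1$. This follows from the Iwasawa main conjecture, which we establish at odd ordinary primes over every number field containing a CM field, for the trivial branch and for the branches attached to such varieties. The proof uses neither an Euler system nor Eisenstein congruences. It starts from a refined $p$-adic class number formula for the $L$-functions of Katz and Kings--Sprang, and propagates this formula along $p$-adic families by a rigidity argument.
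\end{abstract}

\maketitle

\section*{Introduction}

The $p$-adic counterpart of Beilinson's conjectures, formulated by Perrin-Riou \cite{PR}, expresses the values of a $p$-adic $L$-function outside its range of interpolation through syntomic regulators, such as those of \cite{Bes,DM}. The model is the class number formula of Colmez \cite{Col} for a totally real field, where the regulator is the $p$-adic logarithm of units. Such formulas are wanted because they tie $L$-functions to arithmetic. An early success of this idea was the theorem of Coates and Wiles \cite{CW}: an elliptic curve over $\QQ$ with complex multiplication and $L(1)\neq0$ has finitely many rational points.

That proof, and its extensions by Arthaud \cite{Art} and Rubin \cite{Rub}, rest on elliptic units. They require the torsion points to generate an abelian extension of an imaginary quadratic field. Automorphic methods reach certain varieties coming from totally real fields, see \cite{Nek}. In general the $p$-adic $L$-function is available, by Katz \cite{Katz} for CM fields and by Kings and Sprang \cite{KS} for their finite extensions, but no Euler system is known. For CM fields the main conjecture was stated by Hida and Tilouine \cite{HT}. Under hypotheses on $p$ and on the branch, Hsieh \cite{Hs}, completed by Burungale, He, Tian and Ye \cite{BHTY}, proved that the $L$-function divides the characteristic series. This divisibility produces Selmer classes, but does not bound them.

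Our purpose is to show that the class number formula, suitably refined, is enough to obtain both divisibilities, over base fields which need not be CM, Galois or solvable.

\begin{thmi}[cf. Th.~\ref{thm:CW}]
Let $A$ be an abelian variety over a number field $L$, such that $\End_L(A)\otimes\QQ$ contains a field $F$ of degree $2\dim A$. Let $p$ be an odd prime which splits completely in $F$, is unramified in $L$, and above which $A$ has good reduction. Then
$$
L(A,1)\neq0\quad\Longleftrightarrow\quad \Sel_{p^\infty}(A/L)\text{ is finite.}
$$
In particular $A(L)$ is finite if $L(A,1)\neq 0$. The same holds for every elliptic curve with complex multiplication over a number field, whether or not its endomorphisms are defined over that field.
\end{thmi}

Now let $L$ be any finite extension of a CM field, and $\Sigma$ the lift to $L$ of a $p$-ordinary CM type. Let $L_\infty/L$ be a $\ZZ_p^r$-extension, with group $\Gamma$, containing the cyclotomic $\ZZ_p$-extension and the $\ZZ_p$-extension $L^\Sigma$ attached to $\Sigma$. For a character $\chi$ of order prime to $p$, let $\mathcal X_\chi$ be the $\chi$-part of the Galois group of the maximal abelian pro-$p$ extension of $L_\infty(\chi)$ unramified outside $\Sigma$. Let $\sL_\chi$ be the $p$-adic $L$-function, and $\omega$ the Teichm\"uller character.

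\begin{thmi}[cf. Th.~\ref{thm:IMC}]
Assume that $p$ is odd and that the fields cut out by $\chi$ and $\omega\chi^{-1}$ are linearly disjoint over $L$. Then $\mathcal X_\chi$ is a torsion module and $\sL_\chi$ generates its characteristic ideal.
\end{thmi}

The hypothesis is empty for $\chi=1$. Nothing is assumed on the ramification of $p$, on class numbers, or on Leopoldt's conjecture. We do not treat the other branches individually, nor $p=2$, nor non-ordinary primes.

Let us describe the proof. To a set $\bv$ of auxiliary primes, split in $L_\infty(\chi)$ in a limiting sense, we attach two multilinear forms with coefficients in the Iwasawa algebra. The first, $\sL_\bv$, is a derivative of the $L$-function in the tame directions. The second, $\sF_\bv$, records the position of a Selmer group inside the local cohomology at $\bv$. For $\bv=\emptyset$ they are the two sides of the main conjecture. We then proceed as follows.
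\begin{enumerate}
\item{\emph{Class number formula}. --} At the trivial character of any field $L$, the derivative is a regulator of $S$-units (Th.~\ref{thm:CNF}). Hence $\sL_\bv$ and $\sF_\bv$ have proportional products over the characters of a finite layer.
\item{\emph{Unique factorization}. --} For suitable $\bv$ the forms $\sF_\bv$ are irreducible. So the factors of the two products match, up to a permutation of the characters.
\item{\emph{Rigidity}. --} By a theorem of Monsky, the permutation comes from an automorphism of a one-parameter family. The functional equation gives a second such description, and the two are compatible only if the automorphism is trivial.
\item{\emph{Integrality}. --} Thus $\sL_\bv$ is a multiple of $\sF_\bv$. As $\sF_\bv$ can be made primitive, we get one divisibility. The class number formula gives the other, as in \cite{Wil,Rub}.
\end{enumerate}

Several ingredients are borrowed. The construction of Section 1 is a variant of that of \cite{KS}. The cocycles of Section 2 are those of Spie\ss\ \cite{Spi} and Dasgupta--Spie\ss\ \cite{DS}, and the shape of Theorem \ref{thm:CNF} is that of Gross's conjecture \cite{Gro}. Leading terms of Katz's function at non-trivial characters are studied in \cite{BS}, assuming the Rubin--Stark conjecture, and in \cite{BH}. The choice of auxiliary primes follows Kolyvagin and Mazur--Rubin \cite{MR}; the use of tame derivatives of the $L$-function itself is close to \cite{Kur}; and the language of ultraprimes is that of \cite{Swe}. To our knowledge Theorem \ref{thm:CNF} and steps (2) and (3) are new.

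\section{The $p$-adic $L$-function}

In this section we construct the $p$-adic $L$-function from a class in equivariant coherent cohomology. The idea and the interpolation theorem are due to Kings and Sprang. We give full details because we need a property of the class, Proposition \ref{prop:residue}, which is not visible in the interpolation formula.

\subsection{CM abelian schemes}

\begin{num}\label{num:notation}
Fix an odd prime $p$, an isomorphism $\CC\simeq\CC_p$, and a CM field $K$ with an \emph{ordinary} CM type: the type and its conjugate induce disjoint sets of $p$-adic places. Let $L$ be a finite extension of $K$, of degree $2d$ over $\QQ$, and $\Sigma$ the set of embeddings of $L$ extending those of the type. The primes above $p$ fall into two sets $\Sp$ and $\Sb$, induced by $\Sigma$ and by its conjugate. Put
$$
\cO_\Sigma=\prod_{\fp\in\Sp}\cO_\fp,\qquad L_\Sigma=\cO_\Sigma[1/p],\qquad U=\cO_\Sigma^\times,\qquad N=\prod_{\sigma\in\Sigma}\sigma:L_\Sigma\to\QQ_p .
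$$
We write $w$ for the number of roots of unity of $L$, and $q_\fc$ for the absolute norm of an ideal $\fc$.

Galois characters are viewed as characters of the finite ideles, uniformizers corresponding to arithmetic Frobenius elements. We let $\kappa$ be the cyclotomic character and put $\psi^*=\kappa\psi^{-1}$. A $p$-adic character $\psi$ has \emph{weight $k\geq1$} if
$$
\psi(a)=\rho(a)N(a_\Sigma)^{-k}
$$
with $\rho$ locally constant. Then $\rho(v)$ has complex absolute value $q_v^{k/2}$. Since $N$ sends units to roots of unity, there are characters of each weight which are unramified outside $\Sp$. A suitable power of any of them cuts out a $\ZZ_p$-extension $L^\Sigma$, in which no prime outside $\Sp$ splits completely.
\end{num}

\begin{num}
Let $R\subset\CC_p$ be a discrete valuation ring, finite over $W(\bar{\mathbb F}_p)$, which we enlarge when needed. We choose it so that the CM abelian variety with period lattice $\cO_K$ has a smooth proper model $A_K$ over $R$. For a fractional ideal $\fb$ of $L$ put $A_\fb=\fb\otimes_{\cO_K}A_K$, so that $A_\fb(\CC)=\CC^\Sigma/\fb$. Put $A=A_{\cO_L}$.

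The formal group of $A$ is the $\Sp$-part of its $p$-divisible group, and is multiplicative. We identify its character group $X$ with the inverse different of $\cO_\Sigma$, in such a way that near a torsion point $\beta\in L_\Sigma/\cO_\Sigma$ the character $[x]$ has the expansion
\begin{equation}\label{eq:expansion}
[x](\beta+z)=e(\Tr x\beta)\exp\Big(\sum_{\sigma\in\Sigma}\sigma(x)\Omega_\sigma z_\sigma\Big).
\end{equation}
Here $e:\QQ_p/\ZZ_p\to\mu_{p^\infty}$ is induced by $\exp(2\pi i\,\cdot)$, and $\Omega_\sigma\in\CC_p^\times$. We make this identification once for $K$ and deduce it for all $L$. Then $\Omega_\sigma$ depends only on $\sigma|_K$. Put $\Omega=\prod_\sigma\Omega_\sigma$, and fix a generator $x_0$ of the $\cO_\Sigma$-module $X$.
\end{num}

\begin{num}
Put $R_m=R/p^m$. The completed local ring of $A\otimes R_m$ at the origin is $R_m[[X]]$. Fix a $\ZZ_p$-basis $x_1,\dots,x_d$ of $X$ and let $\omega_0=\bigwedge_i d\log[x_i]$. By local duality,
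$$
\alpha\mapsto\big(x\mapsto\mathrm{Res}([x]\alpha\omega_0)\big)
$$
identifies the local cohomology $H^d_0(\cO)$ with the module $C_m$ of locally constant functions $X\to R_m$. An element $g\in U$ acts by $(g\phi)(x)=N(g)\phi(gx)$. The composite $C_m[-d]=R\Gamma_0(\cO)\to R_m[[X]]\to R_m$ is a class
$$
\bk\in\Ext^d_U(C_m,R_m).
$$
\end{num}

\subsection{An equivariant class}

\begin{num}
Fix an integral ideal $\fc\neq(1)$ prime to $p$. Let $G\subset L^\times$ be the group of elements which are units at $\Sp$ and at $\fc$. Let $\mathbb A'$ be the ring of finite adeles away from $\Sp$ and $\fc$. Consider
$$
\tilde A=\varprojlim_\fb A_\fb\otimes R_m ,
$$
where $\fb$ runs through the ideals prime to $\Sp$ and $\fc$. The transition maps are finite \'etale, and $G$ acts on $\tilde A$. Both $\mathbb A'$ and $A[\fc]$ are sets of sections of $\tilde A$, and they meet only at the origin.

The ring $\cO_L\otimes\ZZ_p$ acts on $H^1(A_\fb,\cO)$ through its $\Sb$-part. So the transition maps eventually kill $H^1$ modulo $p^m$, and with it all the $H^i=\bigwedge^iH^1$ for $i>0$. Thus $R\Gamma(\tilde A,\cO)=R_m$.

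We compute cohomology by Godement resolutions, so that $G$ acts on complexes. A compact open subset $Z\subset\mathbb A'$ is the preimage of a finite set of points of some $A_\fb$. Passing to the colimit over all $Z$, resp. over those not containing $0$, we get distinguished triangles of $R_m[G]$-modules
$$
\cM[-d]\to R_m\to\mathcal R,\qquad \cM^0[-d]\to R_m\to\mathcal R^0 .
$$
Here $\mathcal R$ and $\mathcal R^0$ are the colimits of $R\Gamma(\tilde A-Z,\cO)$. The module $\cM$ is $\mathcal S(\mathbb A')\otimes C_m$, where $\mathcal S$ denotes locally constant functions with compact support, and $\cM^0$ is the kernel of the evaluation $\cM\to C_m$ at $0$.

Evaluation on the zero-cycle $D=\sum_{y\in A[\fc]}\big((y)-(0)\big)$ is an equivariant map $\ev_D:\mathcal R^0\to R_m$. It vanishes on $R_m$ because $D$ has degree zero. Since $\Hom(R_m[1],R_m)=0$, it factors through a unique class
$$
\bz\in\Ext^{d-1}_G(\cM^0,R_m).
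$$
These classes are compatible as $m$ varies.
\end{num}

\begin{prop}\label{prop:residue}
Let $\partial\in\Ext^1_G(C_m,\cM^0)$ be the class of $0\to\cM^0\to\cM\to C_m\to0$. Then
$$
\bz\circ\partial=\pm(q_\fc-1)\,\bk .
$$
\end{prop}
\begin{proof}
By the octahedral axiom there is a triangle $C_m[-d]\xrightarrow{b}\mathcal R^0\to\mathcal R$, and $\bz\circ\partial=\pm\ev_D\circ b$. The sum of the evaluations at the non-zero points of $A[\fc]$ factors through $\mathcal R$, so it kills $b$. Restriction to the local ring $\cO_0$ maps our triangle to
$$C_m[-d]\to\cO_0\to R\Gamma(\mathrm{Spec}\,\cO_0-\{0\},\cO),
$$
by the identity on $C_m$. Hence $\ev_0\circ b=\bk$.
\end{proof}

\subsection{The measure}

\begin{num}\label{num:measure}
Choose a complement to the roots of unity in $L^\times$. For a finite set $T$ of primes, let $E_T$ be the group of $T$-units in this complement. It is free of rank $d-1+|T|$; we fix a fundamental class $[E_T]$ and put $E=E_\emptyset$. Let $\Cl_T$ be the $T$-class group and $h_T$ its order.

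Let $S$ be a non-empty finite set of primes, disjoint from $\Sp$ and prime to $\fc$. Let $\cG_S$ be the Galois group of the maximal abelian extension unramified outside $\Sp\cup S$. Let $\psi:\cG_S\to R'^\times$ be a character with open kernel, where $R'$ is an $R$-algebra of finite length. Define $\phi_\psi$ on $X$ by
$$
\phi_\psi(gx_0)=\psi(g)^{-1}N(g)^{-1}\quad(g\in U),\qquad \phi_\psi=0\text{ outside }Ux_0 .
$$
The test function
$$
\varphi_\psi=\phi_\psi\otimes\bigotimes_{v\in S}\psi_v1_{\cO_v^\times}\otimes\bigotimes_{v\notin S}1_{\cO_v}\ \in\ \cM^0\otimes R'
$$
is invariant under $E$. For an idele $a$ trivial at $\Sp$ and $\fc$, put $(a\varphi)(y)=\varphi(a^{-1}y)$. We define
$$
\mu_S(\psi)=\sum_{a}\psi(a)\,\langle\bz,\ a\varphi_\psi\otimes[E]\rangle ,
$$
where $a$ runs through such ideles representing $\Cl_\emptyset$. A change of representative replaces $\psi(a)\,a\varphi_\psi$ by its translate under an element of $G$, so it does not affect the sum. Taking the universal character, we obtain a measure $\mu_S\in R[[\cG_S]]$.

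For $\fp\in\Sp$, let $\gamma_\fp$ be Tate's local factor, defined by $Z(\hat\phi,\nu^{-1}|\cdot|)=\gamma_\fp(\nu)Z(\phi,\nu)$, for the additive character $e(-\Tr)$ and the self-dual measure.
\end{num}

\begin{thm}[cf. \cite{Katz,KS}]\label{thm:interpolation}
There is a $p$-adic unit $c$ such that, for every character $\psi=\rho N^{-k}$ of $\cG_S$ of weight $k\geq1$,
$$
\frac{\mu_S(\psi)}{w\,(\psi(\fc)-q_\fc)}
=\pm c\,\psi(x_0)\,\frac{(k-1)!^d}{\Omega^k}\prod_{\fp\in\Sp}\gamma_\fp(\rho|\cdot|)\cdot L^{\Sp\cup S}(\rho^{-1},0).
$$
The sign depends only on $k$. The superscript indicates the Euler factors which are removed.
\end{thm}
\begin{proof}
The function $\phi=\phi_\psi N^{1-k}$ is locally constant on $X$. Let $\hat\phi$ be its Fourier transform, for the measure giving $X$ volume $1$. Let $\hat\varphi$ be the Schwartz function on the finite adeles obtained from $\varphi_\psi$ by putting $\hat\phi$ at $\Sp$ and $1_{\cO_v}$ at the primes dividing $\fc$. Fix $a$, and let $\fb$ be prime to $\Sp$ and $\fc$, and such that $a\hat\varphi$ is periodic under $\fb$. By \eqref{eq:expansion}, $a\varphi_\psi$ is the reduction of the class $\alpha$ in the local cohomology of $A_\fb$ whose principal part at $\beta\in L/\fb$ is
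$$
\frac{(k-1)!^d}{\Omega^k\det(\sigma x_i)}\ \hat\varphi(a^{-1}\beta)\prod_\sigma(z_\sigma-\sigma\beta)^{-k}.
$$
Let $Z$ be its support.

By Dirichlet's unit theorem, no character of $E$ occurring in $H^i(A_\fb(\CC),\cO)$, $0<i<d$, is trivial. So in characteristic zero, a lift of $\alpha$ to the equivariant cohomology $H^{d-1}_E(A_\fb-Z,\cO)$ is unique up to $H^{d-1}(E,\CC)$, which $\ev_D$ kills. If an analytic lift $\Phi$ exists, then by GAGA the obstruction to an algebraic lift is torsion. A multiple of $\alpha$ then lifts over $R$. Reducing modulo $p^m$ for all $m$ gives
$$
\langle\bz,a\varphi_\psi\otimes[E]\rangle=\pm\langle\ev_D\Phi,[E]\rangle .
$$

Let $\epsilon\in E$ act on $t\in\RR_{>0}^\Sigma$ by $t_\sigma\mapsto|\sigma\epsilon|^{-2}t_\sigma$, and let $\mathcal T$ be the hypersurface $\prod t_\sigma=1$. Equivariant cohomology is computed by invariant forms on $(A_\fb(\CC)-Z)\times\mathcal T$, with differential $\bar d=\bar\partial+d_t$. The form
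$$
\Theta(z,t)=\prod_\sigma\Big(-\frac{\partial}{\partial z_\sigma}\Big)^{k-1}\ \bigwedge_\sigma\frac{\bar d\,e^{-t_\sigma|z_\sigma|^2}}{z_\sigma}
$$
is smooth and $\bar d$-closed. Sum $\hat\varphi(a^{-1}\beta)\Theta(z-\beta,t)$ over $\beta\in L$, and integrate along the rays of $\RR_{>0}^\Sigma$. Away from $Z$ the integrand decays exponentially at infinity. By Poisson summation it does so at $0$ as well, since the constant Fourier coefficient is a multiple of $\phi(0)=0$. We get a closed invariant form $\Phi'$ of degree $d-1$.

For $k=1$, the integral of $\Theta$ along rays is $\pm\prod z_\sigma^{-1}$ times the pullback of the normalized volume form of the simplex under $(t_\sigma|z_\sigma|^2/\sum t_\tau|z_\tau|^2)_\sigma$. This is the Dolbeault representative of the \v Cech cocycle $\prod z_\sigma^{-1}$. Near $\beta$, the other terms of the sum contribute a smooth form. After differentiating, we see that $\Phi=\pm\Phi'/\Omega^k\det(\sigma x_i)$ lifts $\alpha$ for every $k$.

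Insert the factor $\prod t_\sigma^\nu$, restrict to $D$ and unfold over $E$. This shows that $\langle\ev_D\Phi',[E]\rangle$ is, up to sign, the value at $\nu=0$ of the entire function
$$
\Gamma(k+\nu)^d\sum_{\beta\in L^\times/E}\hat\varphi_D(a^{-1}\beta)N(\beta)^{-k}|N_{L/\QQ}\beta|^{-\nu}.
$$
Here $\hat\varphi_D$ has the factor $1_{\fc^{-1}}-q_\fc1_{\cO}$ at $\fc$. Summing over $a$ gives $w$ times Tate's integral of $\hat\varphi_D$ against $\rho^{-1}$. The local factors are $1$ at $S$, and the Euler factors times $\psi(\fc)-q_\fc$ at $\fc$. At $\Sp$ we find
$$
[X:\cO_\Sigma]^{-1/2}\,\psi(x_0)N(x_0)|x_0|\prod_\fp\gamma_\fp(\rho|\cdot|).
$$
Finally $N(x_0)|x_0|$ and $[X:\cO_\Sigma]^{1/2}\det(\sigma x_i)$ are $p$-adic units.
\end{proof}

\begin{num}\label{num:formalism}
Let $\sL_S(\psi)$ denote the left-hand side of the theorem, viewed in the total ring of fractions of $R[[\cG_S]]$. A measure is determined by its values on the characters of a fixed weight. This has three consequences.
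\begin{enumerate}
\item{\emph{Euler factors}. --} $\sL_S$ does not depend on $\fc$, and $\sL_{S\cup u}(\psi)=(1-\psi(u)^{-1})\sL_S(\psi)$ for $\psi$ unramified at $u\notin S$.
\item{\emph{Factorization}. --} Let $L'/L$ be abelian and unramified outside $\Sp\cup S$. By the Artin formalism and the inductivity of local constants \cite[\S3.4]{Tate}, there are a $p$-adic unit $c'$ and an idele $a$ such that
$$
\sL_{L',S}(\psi\circ\Nm)=c'\psi(a)\prod_{\theta\in\Gal(L'/L)^\vee}\sL_{L,S}(\theta\psi).
$$
\item{\emph{Functional equation}. --} We mark with a star the objects attached to $\bar\Sigma$. If $\psi$ has weight $1$ for $\Sigma$, then $\psi^*$ has weight $1$ for $\bar\Sigma$. Fix a character $\chi$ of order prime to $p$, and let $B$ be the set of primes not above $p$ where it ramifies. Let $T$ be a further set of primes, prime to $p$, $B$ and the different. Consider the characters $\psi$ such that $\psi/\chi$ is a pro-$p$ character unramified outside $p$ and $T$. For $v\in T$ put
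$$
n_v=\sum_{x}\psi_v(x),\qquad g_v=\sum_{x}\psi_v(x)e_v(x/\varpi_v),
$$
where $x$ runs through the non-zero residue classes, $\varpi_v$ is a uniformizer and $e_v$ an unramified additive character. Tate's factor is
$$
\gamma_v(\psi^{-1})=\psi(\varpi_v)^{-1}g_v+q_v^{-1}n_v\,L_v(\psi^{*-1},0).
$$
At the primes of $B$ it is a constant times a value of $\psi$. So the complex functional equation in weight $1$ gives, for some $c''\neq0$ and some idele $a$ which do not depend on $T$,
$$
\sL_{\Sb\cup B\cup T}(\psi)=c''\psi(a)\sum_{T'\subset T}\ \prod_{v\in T'}\psi(\varpi_v)^{-1}g_v\prod_{v\in T-T'}q_v^{-1}n_v\cdot\sL^*_{\Sp\cup B\cup T'}(\psi^*).
$$
After clearing the denominators due to $w$ and $\fc$, each term is a measure. Indeed $n_v$ is the norm element of the inertia group, so its product with a measure of smaller level makes sense.
\end{enumerate}
\end{num}

\section{The class number formula}

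In this section we compute the derivatives of $\mu_S$ at the trivial character.

\subsection{The local class}

For $g_1,\dots,g_d\in U$ put
$$
\br(g_1,\dots,g_d)=\prod_{\fp\in\Sp}(1-q_\fp^{-1})\cdot\det(\log g_1,\dots,\log g_d),
$$
the determinant being taken in a $\ZZ_p$-basis $e_1,\dots,e_d$ of $\cO_\Sigma$. The function $\phi_1$ attached to the trivial character is $U$-invariant.

\begin{prop}\label{prop:local}
The class $\phi_1^*\bk\in H^d(U,R_m)$ takes the value $\pm\br(g_1,\dots,g_d)$ on $g_1\wedge\dots\wedge g_d$.
\end{prop}
\begin{proof}
Everything is defined over $\ZZ/p^m$. Over $\ZZ/p^m[[X]]$, the complex $R\Hom(C_m[-d],\ZZ/p^m)$ is $\ZZ/p^m$, generated by $\bk$. By the Hochschild--Serre spectral sequence, $\bk$ is the only equivariant class with this underlying class. This holds for all modules over the crossed product with $U$, and also for the discrete modules over the profinite group $X\rtimes U$. So $\bk$ comes from the latter category. The classes $\phi_1^*\bk$ are therefore continuous, and in the limit they define an alternating form $c\,\br$ with $c\in\QQ_p$.

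Put $U_m=1+p^m\cO_\Sigma$. The group $H=p^mX\rtimes U_m$ acts on the ball $x_0+p^mX$. Modulo $p^m$, the restriction of $\phi_1$ to this ball is its characteristic function, which is $H$-invariant. Let $\beta\in H^d(H,\ZZ/p^m)$ be the pullback of $\bk$ by this function.

Let $y_1,\dots,y_d$ be the coordinates of $p^{-m}(x-x_0)$ in the basis $(e_ix_0)$. Modulo $p^m$, the group $H$ acts on the $y_i$ by translations, and this defines homomorphisms $\xi_i:H\to\ZZ/p^m$. The product of $\xi_i$ with the characteristic function is the coboundary of $y_i$ in $C_m$. Hence $\xi_i\cup\beta=0$. By Hochschild--Serre again, $H^*(H,\ZZ/p^m)$ is the exterior algebra on the $\xi_i$ and on $d$ further homomorphisms. So $\beta$ is a multiple of $\xi_1\cdots\xi_d$.

The constant function $1$ is the fraction $1/\prod([x_i]-1)$, so $1^*\bk$ is the Koszul class, which takes the value $\pm1$ on a basis of $X$. By corestriction, $\beta$ takes the value $\pm1$ on a basis of $p^mX$. Thus $\beta=\pm\xi_1\cdots\xi_d$, and $\beta$ takes the value $\pm1$ on the elements $g_i=\exp(p^me_i)$. Now $\phi_1$ is the sum of $[U:U_m]$ translates of its restriction to the ball, and $\br(g_1,\dots,g_d)=[U:U_m]$. So $c\equiv\pm1$ modulo $p^m$, for every $m$.
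\end{proof}

\subsection{Derivatives}

\begin{num}
Keep the notation of \ref{num:measure}. For $v\in S$, let $L_v^\times$ act on $\mathcal S(L_v)\otimes R'$ by $(a\cdot f)(y)=\psi_v(a)f(a^{-1}y)$. Then
$$
\xi_v(a)=\psi_v\cdot(1_{a\cO_v}-1_{\cO_v})
$$
is a $1$-cocycle with values in $\mathcal S(L_v^\times)\otimes R'$. If $\psi_v=1$ and $\lambda_v:L_v^\times\to R'$ is a locally constant homomorphism, there is also the cocycle
$$
\xi(\lambda_v)(a)=\lambda_v\cdot(1_{a\cO_v}-1_{\cO_v})-\lambda_v(a)1_{a\cO_v},
$$
with values in $\mathcal S(L_v)\otimes R'$.

Let $\bv=\{v_1,\dots,v_s\}\subset S$, and let $\varphi^\bv_\psi$ be the product of the factors of $\varphi_\psi$ outside $\bv$. Given cocycles $\zeta_v$ for $v\in\bv$, put
\begin{equation}\label{eq:I}
I(\zeta)=\sum_{a\in\Cl_\bv}\psi(a)\,\big\langle\bz,\ (a\varphi_\psi^\bv\otimes\zeta_{v_1}\cup\dots\cup\zeta_{v_s})\cap[E_\bv]\big\rangle .
\end{equation}
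This makes sense if $\bv\neq S$, or if some $\zeta_v$ vanishes at the origin.

\emph{Adding a prime $v\in S$ to $\bv$, with the cocycle $\xi_v$, changes $I$ at most by a sign.} Indeed $E_{\bv\cup v}=E_\bv\times\pi^\ZZ$, where $f=\ord_v\pi$ is the order of $v$ in $\Cl_\bv$. The cocycle $\xi_v$ vanishes on units. So $\xi_v\cap[E_{\bv\cup v}]$ is the corestriction of $\pm\xi_v(\pi)\otimes[E_\bv]$, and
$$
\xi_v(\pi)=-\sum_{0\leq i<f}\psi(\varpi_v^i)\,\varpi_v^i(\psi_v1_{\cO_v^\times}).
$$
\end{num}

\begin{df}
Assume $\bv\neq S$ and $\psi_v=1$ for $v\in\bv$. We write $\mu_S^\bv(\psi;\lambda)$ for \eqref{eq:I} with $\zeta_v=\xi(\lambda_v)$. It is linear in each $\lambda_v$.
\end{df}

\begin{prop}\label{prop:derivative}
\begin{enumerate}
\item If $\lambda_v=\ord_v$, then $\mu_S^\bv(\psi;\lambda)=\pm\mu_{S-v}^{\bv-v}(\psi;\lambda)$.
\item Adding to $S$ a prime $u$ where $\psi$ is unramified multiplies $\mu_S^\bv$ by $1-\psi(u)^{-1}$.
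\item Let $\tilde\psi$ be a character of $\cG_S$ with values in $R'[t]/t^{s+1}$, which lifts $\psi$ and satisfies $\tilde\psi_v\equiv1+t\lambda_v$ modulo $t^2$ for $v\in\bv$. Then $\mu_S(\tilde\psi)=\pm t^s\mu_S^\bv(\psi;\lambda)$.
\end{enumerate}
\end{prop}
\begin{proof}
For (1), argue as above with $\xi(\ord_v)(\pi)=-\sum_{1\leq i\leq f}\varpi_v^i1_{\cO_v}$. For (2), write $1_{\cO_u^\times}=(1-\varpi_u)1_{\cO_u}$. For (3), $\mu_S(\tilde\psi)$ is $\pm I$ for the cocycles $\xi_v$ attached to $\tilde\psi$. Subtract from $\xi_v$ the coboundary of $1_{\cO_v}$. The result is congruent to $t\,\xi(\lambda_v)$ modulo $t^2$. The cup product is then divisible by $t^s$, so all other factors can be reduced modulo $t$.
\end{proof}

\subsection{The trivial character}

\begin{num}\label{num:eta}
Assume $|S|=s+1$. Let $\epsilon_1,\dots,\epsilon_{d+s}$ be a basis of $E_S$. Contracting with the form $\br$, we put
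$$
\eta_S=\frac{h_S}{w}\ \iota_\br(\epsilon_1\wedge\dots\wedge\epsilon_{d+s})\ \in\ \textstyle\bigwedge^s(E_S\otimes\QQ_p).
$$
For $v\in S$ choose $\pi_v\in E_S\otimes\QQ$ with divisor $v$. Then we also have
\begin{equation}\label{eq:eta}
\eta_S=\pm\frac{h_\emptyset}{w}\ \iota_\br\Big([E]\wedge\bigwedge_{v\in S}\pi_v\Big).
\end{equation}
Let $\hat U$ be the pro-$p$ part of $U$. Class field theory gives an exact sequence
$$
0\to\mathcal E_S\to\cO_{L,S}^\times\otimes\ZZ_p\to\hat U\to\mathcal C_S\to\Cl_S\otimes\ZZ_p\to0 ,
$$
where $\mathcal C_S$ is the Galois group of the maximal abelian pro-$p$ extension unramified outside $\Sp$ and split at $S$. On a basis of $\hat U$ modulo torsion, $\br$ has the valuation of $|\hat U_{\rm tors}|$. Taking determinants, we see that $\eta_S=0$ if $\mathcal C_S$ is infinite. Otherwise
\begin{equation}\label{eq:index}
\ZZ_p\,\eta_S=|\mathcal C_S|\cdot\textstyle\bigwedge^s\mathcal E_S .
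\end{equation}
\end{num}

\begin{thm}\label{thm:CNF}
Let $S=\bv\sqcup\{u\}$. Write $\lambda(\cdot)$ for the pairing with $\lambda_{v_1}\wedge\dots\wedge\lambda_{v_s}$. Then
$$
\mu_S^\bv(1;\lambda)=\pm(q_\fc-1)\,\lambda(w\,\eta_S).
$$
\end{thm}
\begin{proof}
Add $u$ to $\bv$ with the cocycle $\xi_u$. It is the coboundary of $1_{\cO_u}$ in $\mathcal S(L_u)$. So the cup product in \eqref{eq:I} is the image under $\partial$ of the value at the origin of the remaining factors. Since $\xi(\lambda_v)(a)$ takes the value $-\lambda_v(a)$ at $0$, this value is $\pm\phi_1\otimes\lambda_{v_1}\cup\dots\cup\lambda_{v_s}$. By Propositions \ref{prop:residue} and \ref{prop:local}, each of the $h_S$ terms is equal to $\pm(q_\fc-1)\langle\br\cup\lambda_{v_1}\cup\dots\cup\lambda_{v_s},[E_S]\rangle$, with the same sign.
\end{proof}

\section{Analytic and algebraic forms}

In this section we let the auxiliary primes vary, and attach two multilinear forms to their limits.

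\subsection{Ultraprimes}

\begin{num}\label{num:ultra}
Fix a non-principal ultrafilter on the set of integers $m\geq1$. Let $V_{m,n}$ be groups defined, for each $n$, for almost all $m$, and forming a projective system in $n$. By their \emph{limit} we mean the inverse limit over $n$ of their ultraproducts over $m$.

An \emph{ultraprime} $v$ is a sequence of primes $v_m$, up to equality for almost all $m$. Ordinary primes are the constant sequences. Let $H_v$ be the limit of the groups $\Hom(L_{v_m}^\times,\ZZ/p^n)$. We call $v$ \emph{tame} if $q_{v_m}$ tends to $1$ in $\ZZ_p$. In that case $H_v$ is free of rank $2$.

Let $\cK$ be a local field of characteristic $0$ or $p$, with residue characteristic $p$ and uniformizer $\pi$. Let $\psi$ be a character with values in $\cK^\times$, and $S$ a finite set of ultraprimes containing those which divide $p$ or ramify in $\psi$. Take the limit of the Galois cohomology groups of $\cO_\cK/\pi^n(\psi)$ with ramification in $S_m$, and tensor with $\cK$. For fixed $n$ these groups have bounded order. So we get finite-dimensional spaces, exact sequences pass to the limit, and Poitou--Tate duality and the Euler characteristic formulas \cite[Ch.~VII, VIII]{NSW} remain valid.

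Suppose that $v$ is tame and that $\psi$ is trivial at $v$ in the limit. Then the local $H^1$ of both $\psi$ and $\psi^*$ is $H_v\otimes\cK$. After a choice of roots of unity, the Tate pairing becomes a perfect alternating form on $H_v$.

For $S$ disjoint from $\Sp$, take the limit of the $S_m$-units modulo $p^n$, and tensor with $\QQ$. Let $V_S$ be the kernel of the logarithm from this space to $L_\Sigma$. By class field theory, a family $(\lambda_v)_{v\in S}$, with $\lambda_v\in H_v\otimes\QQ$, comes from a global additive character unramified outside $\Sp\cup S$ if and only if $\sum\lambda_v$ vanishes on $V_S$.
\end{num}

\begin{lm}\label{lm:cheb}
Let $\mathcal N$ be the ultrapower of $\Gal(\bar L/L^{\rm ab})$. Let $c_1,\dots,c_r$ be classes in the global $H^1$ of non-trivial characters with values in $\cK^\times$. Assume that the classes attached to the same character are linearly independent.
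\begin{enumerate}
\item The map $\tau\mapsto(c_i(\tau))$ is a homomorphism $\mathcal N\to\cK^r$. Its image is a $\ZZ_p$-module which spans $\cK^r$.
\item Let $\tau_0\in\Gal(\bar L/L(\mu_{p^\infty}))$ and $\tau\in\mathcal N$. Outside any given finite set there is a tame ultraprime whose Frobenius acts as $\tau_0\tau$ on the $c_i$, and as $\tau_0$ in any prescribed sequence of finite abelian extensions.
\end{enumerate}
\end{lm}
\begin{proof}
The span of the image is stable under conjugation, so it is the sum of its isotypic parts. If it were a proper subspace, some non-zero class attached to a single character $\psi$ would vanish on $\mathcal N$. But the kernel of restriction to $L^{\rm ab}$ is killed by all the elements $\psi(\sigma)-1$. For (2), apply Chebotarev's theorem for each $m$.
\end{proof}

\begin{num}\label{num:setting}
From now on $L_\infty/L$ is a $\ZZ_p^r$-extension containing $L^\Sigma$ and the cyclotomic $\ZZ_p$-extension. It also contains $L^{\bar\Sigma}$. Put $\Gamma=\Gal(L_\infty/L)$ and $\Lambda=\ZZ_p[[\Gamma]]$. At each prime above $p$, the decomposition group in $\Gamma$ has rank at least $2$.

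We fix a finite abelian extension of $L$ containing $\mu_p$, whose group $\Delta$ has exponent dividing $p-1$. Let $\tilde L$ be its compositum with $L_\infty$. For a character $\chi$ of $\Delta$, let $B_\chi$ be the set of primes not above $p$ where $\chi$ ramifies. Let $\Psi_\chi$ be the product of $\chi$ with the universal character $\Gamma\to\Lambda^\times$.

A \emph{point} is a character $\psi$ of $\Delta\times\Gamma$ with values in a local field. It is a specialization of one of the $\Psi_\chi$. It is \emph{regular} if $\psi_v\neq1$ for $v\in\Sb$ and $\psi_v\neq\kappa_v$ for $v\in\Sp$. The irregular points lie in a closed subset of codimension at least $2$.

A \emph{split set} is a finite set $\bv$ of tame ultraprimes whose Frobenius elements tend to $1$ in $\Delta\times\Gamma$. A \emph{form} is a multilinear function of $\lambda\in\prod_{v\in\bv}H_v$. For $L'\subset\tilde L$ finite over $L$, the ultraprimes above $\bv$ form a split set of $L'$, which we still denote by $\bv$.
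\end{num}

\subsection{The analytic form}

\begin{num}
Let $R^*$ be the limit of the rings $R/p^n$. It is a complete discrete valuation ring, unramified over $R$, with perfect residue field. Put $\Lambda^*=R^*[[\Gamma]]$. For $S_m=\Sb\cup B_\chi\cup\bv_m$, the elements $\mu_{S_m}^{\bv_m}(\Psi_\chi;\lambda)$ are defined in each finite length quotient of $R[[\Gamma]]$ for almost all $m$. Their limit is a form with coefficients in $\Lambda^*$. We divide it by $w(\Psi_\chi(\fc)-q_\fc)$ and call the result $\sL_{\chi,\bv}(\lambda)$. Its value at a point $\psi$ is written $\sL_\bv(\psi;\lambda)$.

For $\bv=\emptyset$ this is the $p$-adic $L$-function $\sL_\chi$ of the introduction, and we write $\sL(\psi)$ for its values. It is non-zero, by Theorem \ref{thm:interpolation} in a weight $k\geq3$, where the Euler product converges.
\end{num}

\begin{prop}\label{prop:analytic}
\begin{enumerate}
\item Setting $\lambda_v=\ord_v$ in $\sL_{\chi,\bv}$ gives $\pm\sL_{\chi,\bv-v}$.
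\item The form $\sL_{\chi,\bv}$ does not depend on $\fc$, and $w\sL_{\chi,\bv}$ has coefficients in $\Lambda^*$.
\item Let $L'\subset\tilde L$ be finite over $L$. Up to a unit, independent of $\lambda$,
$$
\sL_{L',\bv}(\psi|_{L'};\lambda\circ\Nm)=\prod_{\theta\in\Gal(L'/L)^\vee}\sL_\bv(\theta\psi;\lambda).
$$
\item The forms $\sL_\bv(\psi;\cdot)$ and $\sL^*_\bv(\psi^*;\cdot)$ are non-zero multiples of each other, at every point of characteristic zero.
\end{enumerate}
\end{prop}
\begin{proof}
Point (1) is Proposition \ref{prop:derivative}(1). For the others, choose $\tau_0$ trivial on $\mu_{p^\infty}$ and of infinite order in $\Gamma$. By Lemma \ref{lm:cheb} applied to $V_\bv$, there is a finite set $\mathbf u$ of tame ultraprimes, with Frobenius $\tau_0$ in $\tilde L$, such that $V_\bv$ injects into the local groups at $\mathbf u$. By \ref{num:ultra}, every $\lambda$ then has a non-zero multiple which comes from a global character $\tilde\lambda$ unramified outside $\Sp\cup\bv\cup\mathbf u$.

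By Proposition \ref{prop:derivative}, the limit of the series $\sL_{S_m\cup\mathbf u_m}(\Psi_\chi(1+t)^{\tilde\lambda})$ is
$$
\pm\prod_{u\in\mathbf u}(1-\Psi_\chi(u)^{-1})\cdot\sL_{\chi,\bv}(\lambda)\,t^{|\bv|}+O(t^{|\bv|+1}).
$$
The Euler factors at $\mathbf u$ are non-zero, and so are those at any fixed prime. Now apply \ref{num:formalism} and cancel them. This gives (3) and the independence of $\fc$. The elements $\Psi_\chi(\fc)-q_\fc$ have no common divisor because $r\geq2$, whence (2).

For (4), take $T=\bv_m\cup\mathbf u_m$ in \ref{num:formalism}(3). In a fixed finite length quotient the character has bounded order, while $q_v-1$ is highly divisible by $p$. So $n_v=0$ there for almost all $m$, and $g_v\equiv-1$ modulo $t$. Only the term $T'=T$ survives. The Euler factors at $\mathbf u$ cancel up to units, since $\Psi_\chi^*(u)=\Psi_\chi(u)^{-1}$.
\end{proof}

\subsection{The algebraic form}

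\begin{num}\label{num:algebraic}
Let $\Lambda_n$ be a finite quotient of $\Lambda$. Let $\mathscr G_m$ be the Galois group of the maximal extension unramified outside $p$, $B_\chi$ and $\bv_m$. Consider the homology of $\mathscr G_m$ relative to the local Galois groups at $\Sb$, with coefficients $\Lambda_n(\Psi_\chi^{-1})$.

With residual coefficients, this homology is zero in degree $0$, because $\Sb\neq\emptyset$. By Poitou--Tate duality, and because $\Sp\neq\emptyset$, the global $H^2$ surjects onto the sum of the local $H^2$ at $\Sb\cup\bv_m$. So the homology is zero in degree $3$, and the classes of the local $H_2$ at $\bv_m$ are independent in degree $2$. The Euler characteristic is $d-d=0$. Hence the relative complex is represented by a square matrix over $\Lambda_n$, placed in degrees $2$ and $1$, of bounded size.

For almost all $m$, the local $H_2$ at each prime of $\bv_m$ is free of rank one. These groups split off $s=|\bv|$ zero columns. So the relative $H_1$ has a presentation with $s$ more generators than relations. It receives maps from the local groups $H_1=L_{v_m}^\times\otimes\Lambda_n$. In the limit we get such a presentation of a $\Lambda$-module $Y_\chi^\bv$, with maps $H_v^\vee\to Y_\chi^\bv$.

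The alternating form sends $\lambda_v\in H_v$ to a vector $\lambda_v^\perp\in H_v^\vee$. Append the $s$ vectors $\lambda_v^\perp$ to the relations, and let $\sF_{\chi,\bv}(\lambda)$ be the determinant. This is a form with coefficients in $\Lambda$. It generates the Fitting ideal of $Y_\chi^\bv/(\lambda_v^\perp)$ over the polynomial ring in $\lambda$, so it is well defined up to a unit.

It satisfies (1) and (3) of Proposition \ref{prop:analytic}, up to units. For (1), $\ord_v^\perp$ spans the inertia. For (3), use Shapiro's lemma and the fact that inertia at $B_\chi$ has order prime to $p$ in $\tilde L$.

We put $\sF_\chi=\sF_{\chi,\emptyset}$. The local extensions of $L_\infty$ at $\Sb$ contain the unramified $\ZZ_p$-extension. So $\mathcal X_\chi$ embeds in $Y_\chi^\emptyset$. The cokernel lies in the sum of the local $H_0$ at $\Sb$, which is pseudo-null. Thus $\sF_\chi\neq0$ if and only if $\mathcal X_\chi$ is torsion, and then $\sF_\chi$ generates its characteristic ideal.
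\end{num}

\begin{num}\label{num:plucker}
Let $\psi$ be a regular point with values in $\cK$. The fibre of $Y^\bv_\chi$ at $\psi$ is dual to the space $\Sel^\bv(\psi)$ of classes which are trivial at $\Sb$ and unramified outside $p$ and $\bv$. Let $\Sel^\bv(\psi^*)^*$ be the analogous space for $\bar\Sigma$. Their images in $\bigoplus H_v\otimes\cK$ are orthogonal complements of each other.

For non-zero vectors $\lambda_v\in H_v\otimes\cK$, let $\Sel_\lambda(\psi)$ and $\Sel_\lambda(\psi^*)^*$ be the subspaces of classes which are multiples of $\lambda_v$ at each $v$. They have the same dimension, by the Euler characteristic formula. They vanish if and only if $\sF_\bv(\psi;\lambda)\neq0$.

We say that $\bv$ is \emph{good} at $\psi$ if the form $\sF_\bv(\psi;\cdot)$ is non-zero. Then both spaces have dimension $s$ and inject into $\bigoplus H_v\otimes\cK$. If $(c_j)$ and $(c_j^*)$ are bases, then up to non-zero constants
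\begin{equation}\label{eq:plucker}
\sF_\bv(\psi;\lambda)=\det\langle c_j,\lambda_v\rangle=\det\langle c_j^*,\lambda_v\rangle .
\end{equation}
The second equality holds because $\bigoplus\cK\lambda_v$ is Lagrangian. So \emph{at regular points, $\sF_\bv(\psi;\cdot)$ and $\sF^*_\bv(\psi^*;\cdot)$ are non-zero multiples of each other}.

We say that $\bv$ is \emph{linked} at $\psi$ if there are $v_*\in\bv$ and $\lambda^0$ with the following properties. First, $\sF_\bv(\psi;\lambda^0)\neq0$. Second, for each $v\neq v_*$, fixing all the other variables at $\lambda^0$ gives a non-degenerate bilinear form on $H_v\times H_{v_*}$. This is an open condition on $\psi$. It implies that $\sF_\bv(\psi;\cdot)$ is absolutely irreducible, since the factors of a multilinear form involve disjoint sets of variables.
\end{num}

\begin{lm}\label{lm:enlarge}
Let $\psi_1,\dots,\psi_k$ be regular points. Every split set is contained in a split set $\bv$ which is good at all of them. Assume moreover that they have characteristic zero. Then:
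\begin{enumerate}
\item $\bv$ can be chosen linked at all of them;
\item if $\psi_1,\psi_2,\psi_1^*,\psi_2^*$ are distinct, $\bv$ can be chosen so that $\sF_\bv(\psi_1;\cdot)$ and $\sF_\bv(\psi_2;\cdot)$ are linearly independent.
\end{enumerate}
\end{lm}
\begin{proof}
Goodness is preserved by enlarging the set, so we first consider a single point $\psi$. Suppose $\Sel_\lambda(\psi)\neq0$, and take non-zero classes $c$ in it and $c^*$ in $\Sel_\lambda(\psi^*)^*$. By Lemma \ref{lm:cheb}, and since a group is not the union of two proper subgroups, there is $\tau\in\mathcal N$ with $c(\tau)\neq0$ and $c^*(\tau)\neq0$. Add an ultraprime $v$ with Frobenius $\tau$. Because $c^*(\tau)\neq0$, duality shows that relaxing the condition at $v$ produces no new class. Because $c(\tau)\neq0$, imposing a ramified line at $v$ lowers the dimension by one. We conclude by induction.

Now let $\bv$ be non-empty and good at all the points. Choose $\lambda^0$ at which none of the forms vanishes. At each point, let $c_v$ be the class which is a multiple of $\lambda^0_{v'}$ at all $v'\neq v$, and has $\langle c_v,\lambda_v^0\rangle=1$. Define $c_v^*$ in the same way. Add an ultraprime $v_*$ with Frobenius $\tau\in\mathcal N$, and put $\lambda^0_{v_*}=\ord_{v_*}$. There is one new class $c_{v_*}$.

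At $v_*$, the class $c_v$ is $c_v(\tau)\lambda^0_{v_*}$. At $v$, the class $c_{v_*}$ is $\pm c_v^*(\tau)\lambda_v^0$, by its orthogonality to $c_v^*$. Normalize the new form by the value $1$ at $\lambda^0$. By \eqref{eq:plucker}, the bilinear form on $H_v\times H_{v_*}$ then has determinant
$$
\pm\,c_v(\tau)\,c_v^*(\tau),
$$
in bases and with a sign which do not depend on the point. In characteristic zero the image in Lemma \ref{lm:cheb} is Zariski dense. So $\tau$ can be chosen to make all these determinants non-zero, which gives (1). In case (2), the four classes belong to distinct characters. So $\tau$ can be chosen to make the determinants at $\psi_1$ and $\psi_2$ different.
\end{proof}

\section{The main conjecture}

In this section we compare the two forms, first at characters of finite order and then everywhere.

\subsection{Characters of finite order}

\begin{num}
A \emph{line} is a surjection $\ell:\Gamma\to\ZZ_p$ which does not define the cyclotomic extension, and is non-zero on the decomposition group of each prime of $\Sb$. Fix a line $\ell$ and a character $\chi$ of $\Delta$. Let $\Theta_n$ be the set of characters $\chi^j\theta$, where $j$ is arbitrary and $\theta$ is a character of exact order $p^n$ factoring through $\ell$. They are regular for large $n$.
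\end{num}

\begin{prop}\label{prop:torsion}
The following holds for all large $n$. Let $\bv$ be a split set which is good at all $\theta\in\Theta_n$. Then there is a constant $c\neq0$ such that
$$
\prod_{\theta\in\Theta_n}\sL_\bv(\theta;\lambda)=c\prod_{\theta\in\Theta_n}\sF_\bv(\theta;\lambda).
$$
If $\bv=\emptyset$, then $c$ is a $p$-adic unit.
\end{prop}
\begin{proof}
Let $M\subset M'$ be the composita of $L(\chi)$ with the layers of degree $p^{n-1}$ and $p^n$ of the line. For $n$ large, no prime of $\Sb$ splits in $M'/M$, and $M'\not\subset M(\mu_{p^\infty})$. By the factorization of both forms, it suffices to prove the statement over $M$, for the product over the non-trivial characters $\theta$ of $\Gal(M'/M)$. From now on all primes are primes of $M$.

\emph{Auxiliary primes.} Let $\delta=\dim V_\emptyset$. The Galois group $\mathcal C_\emptyset$ has rank $\delta+1$, and the cyclotomic extension meets the corresponding field in a finite extension. So we can choose $\tau_0,\dots,\tau_\delta$, trivial on $\mu_{p^\infty}$ and non-trivial on $M'$, whose images span $\mathcal C_\emptyset\otimes\QQ$. By Lemma \ref{lm:cheb} there are tame ultraprimes $u_1,\dots,u_\delta$ with these images $\tau_1,\dots,\tau_\delta$, whose power residue symbols form a basis of the dual of $V_\emptyset$. Put
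$$
S_1=\Sb\cup\bv\cup\{u_1,\dots,u_\delta\},\qquad S=S_1\cup\{u\},
$$
where $u$ is a further tame ultraprime, with Frobenius $\tau_0\tau$ for some $\tau\in\mathcal N$. We require its Frobenius to be $\tau_0$ in $M'$, and in the ray class fields of modulus $p^m\prod_{v\in S_1}v_m$.

Let $\eta_M$ be the limit of the elements $\eta_{S_m}$, and view $\lambda(\eta_M)$ as a multilinear function of $(\lambda_v)_{v\in S_1}$. By \eqref{eq:eta} and our choice of $u$, it does not depend on $\tau$. It is non-zero: take the power residue symbols at the $u_i$ and the valuations elsewhere, and use \eqref{eq:index}, the orders of the groups $\mathcal C_{S_m}$ being bounded.

By \ref{num:ultra}, the family $(\lambda_v)_{v\in S_1}$ comes from a global character unramified outside $\Sp\cup S$ as soon as $-\sum\lambda_v$ agrees on $V_{S_1}$ with the power residue symbol at $u$. As $\tau$ varies, this symbol fills an open subset of the dual of $V_{S_1}$, by Lemma \ref{lm:cheb}. Moreover $V_{S_1}$ injects into the local groups at $S_1$. So the families which come from a global character, for some choice of $u$, are Zariski dense.

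\emph{The analytic side.} Take such a family, scaled so that the global character $\tilde\lambda$ is integral. Apply \ref{num:formalism}(2) to $M'/M$ and to $(1+t)^{\tilde\lambda}$, and pass to the limit. The primes of $\bv$ split in $M'$, and the other primes of $S$ do not. Compare the coefficients of the lowest power of $t$, using Proposition \ref{prop:derivative} and Theorem \ref{thm:CNF} for both fields. Up to a unit,
\begin{equation}\label{eq:ratio}
(\lambda\circ\Nm)(\eta_{M'})=\lambda(\eta_M)\cdot p^{\delta+1}\prod_{\theta\neq1}\sL_\bv(\theta;\lambda).
\end{equation}
The power of $p$ is the product of the Euler factors at $u$ and the $u_i$. The unit does not depend on $\lambda$ or, up to sign, on $u$.

\emph{The algebraic side.} Decompose the $S$-units of $M'$, and $M'_\Sigma$, into their invariant and non-invariant parts under $\Gal(M'/M)$. The non-invariant part of the $S$-units involves only the primes of $\bv$. The kernel of the logarithm on it is $\bigoplus_{\theta\neq1}\Sel^\bv(\theta^*)^*$, by Kummer theory. Since $\bv$ is good, this kernel has dimension $(p-1)|\bv|$, so the logarithm is surjective on the non-invariant part. By \eqref{eq:eta}, $\eta_{M'}$ is therefore the exterior product of $\eta_M$ with a generator of the top exterior power of this kernel, and the generator does not depend on $u$. By \eqref{eq:plucker},
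$$
(\lambda\circ\Nm)(\eta_{M'})=c_0\,\lambda(\eta_M)\prod_{\theta\neq1}\sF_\bv(\theta;\lambda),\qquad c_0\neq0 .
$$
Comparing with \eqref{eq:ratio} on a Zariski dense set, we cancel $\lambda(\eta_M)$ and obtain the first assertion.

\emph{Valuations.} Let $\bv=\emptyset$. Take $m$ in the ultrafilter, and write $S$ for $S_m$ and $s=|S|-1$. The groups $\mathcal C_{M,S}$ and $\mathcal C_{M',S}$ are finite, of bounded order. The modules $\mathcal E_S$ for $M$ and $M'$ are free of the same rank, so Galois acts trivially on the second, and they are equal. On this module the norm is multiplication by $p$. By \eqref{eq:index} and \eqref{eq:ratio}, the product $p^{\delta+1}\prod_{\theta\neq1}\sL(\theta)$ has the valuation of
\begin{equation}\label{eq:order}
p^s\,|\mathcal C_{M',S}|/|\mathcal C_{M,S}| .
\end{equation}

Let $Y(\cdot)$ be the $H_1$ of $M$ relative to the local Galois groups at all primes of $S$. As in \ref{num:algebraic}, the relative complex is a square matrix. Removing the $\delta+1$ inert primes from $S$, we see that $Y(\ZZ_p[\zeta_p])$ is finite, with the valuation of $p^{\delta+1}\prod_{\theta\neq1}\sF(\theta)$. The corresponding $H_2$ is then zero. So the norm element gives an exact sequence
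$$
0\to Y(\ZZ_p)\to Y(\ZZ_p[\Gal(M'/M)])\to Y(\ZZ_p[\zeta_p])\to0 .
$$
The first two terms are extensions of $\ker(\ZZ_p^S\to\ZZ_p)$ by $\mathcal C_{M,S}$ and by $\mathcal C_{M',S}$. As no prime of $S$ splits, the map induced on this kernel is multiplication by $p$. Hence $Y(\ZZ_p[\zeta_p])$ has order \eqref{eq:order}.
\end{proof}

\subsection{Rigidity}

\begin{num}\label{num:monsky}
We use the following theorem of Monsky \cite[Th.~2.6]{Mon}. The zeros in $\mu_{p^\infty}^2$ of a non-zero element of $\ZZ_p[[\ZZ_p^2]]$ lie in finitely many sets of the form $\{\zeta^\alpha\zeta'^\beta=\varepsilon\}$, where $(\alpha,\beta)\in\ZZ_p^2$ is primitive and $\varepsilon\in\mu_{p^\infty}$.

The same holds with coefficients in a finite extension of $R^*$. Indeed, take the norm to the ring of Witt vectors, and then apply a continuous $\ZZ_p$-linear form to the coefficients.

For two forms $P$ and $Q$, we write $P\wedge Q=0$ to say that they are linearly dependent.
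\end{num}

\begin{prop}\label{prop:line}
Let $\psi=\chi\psi_0$, where $\psi_0:\Gamma\to1+p\ZZ_p$ is non-trivial and factors through a line $\ell$. Then there is a point
$$
\psi_1=\chi^j\,\varepsilon\,\psi_0^a ,
$$
with $a\in\ZZ_p^\times$ and $\varepsilon$ a character of finite order factoring through $\ell$, such that $\sL_\bv(\psi;\cdot)\wedge\sF_\bv(\psi_1;\cdot)=0$ for all split sets $\bv$.
\end{prop}
\begin{proof}
Let $\theta$ and $\theta'$ be two independent variable characters of the line. For each $j$, consider the coefficients of $w\sL_\bv(\chi\theta;\cdot)\wedge\sF_\bv(\chi^j\theta';\cdot)$, for all $\bv$. They generate an ideal $\mathfrak a_j$ of $R^*[[\ZZ_p^2]]$. This ring is noetherian, and the forms of a split set are specializations of those of any larger one. So a single $\bv$ suffices to generate all the $\mathfrak a_j$.

By Lemma \ref{lm:enlarge}, we may assume that $\bv$ is linked at one point of each component $\chi^j$ of the line. It is then linked at all points of $\Theta_n$ for large $n$. In Proposition \ref{prop:torsion} the factors on the right are irreducible, and all factors have the same degree. By unique factorization, for each $\theta$ of order $p^n$ there are $j$, and $\theta'$ of order $p^n$, such that $(\theta,\theta')$ is a zero of $\mathfrak a_j$.

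Some $j$ occurs for infinitely many $n$. If $\mathfrak a_j=0$, take $a=1$ and $\varepsilon=1$. Otherwise, by \ref{num:monsky}, infinitely many of these pairs satisfy a single relation $\theta^\alpha\theta'^\beta=\varepsilon'$. Since $\theta$ and $\theta'$ have equal and unbounded orders, $\alpha$ and $\beta$ are both units. So the relation reads $\theta'=\varepsilon\theta^a$. Along this curve the elements of $\mathfrak a_j$ are series in one variable with infinitely many zeros. Hence they vanish identically, and we can put $\theta=\psi_0$.
\end{proof}

\begin{thm}\label{thm:proportional}
Assume that the fields cut out by $\chi$ and $\chi^*=\omega\chi^{-1}$ are linearly disjoint. Then $\sL_{\chi,\bv}\wedge\sF_{\chi,\bv}=0$ for every split set $\bv$.
\end{thm}
\begin{proof}
Let $\kappa_0$ be the pro-$p$ part of $\kappa$. Consider the characters $\psi=\chi\psi_0$, with $\psi_0:\Gamma\to1+p\ZZ_p$, which satisfy the following conditions:
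\begin{itemize}
\item $\sL(\psi)\neq0$;
\item $\log\psi_0$ and $\log\kappa_0$ are linearly independent on the decomposition group of each prime above $p$;
\item the $\ZZ_p$-extensions cut out by $\psi_0$ and $\psi_0^*=\kappa_0\psi_0^{-1}$ are linearly disjoint.
\end{itemize}
The first two conditions are open and dense. For the third, write $\log\kappa_0=p^e\ell_0$ with $\ell_0$ primitive. The condition holds when $\log\psi_0=p^{e+1}\ell$ with $\ell$ and $\ell_0$ independent modulo $p$. So these characters are Zariski dense, and it suffices to prove the theorem at one of them.

Apply Proposition \ref{prop:line} to $(\Sigma,\psi)$ and to $(\bar\Sigma,\psi^*)$. We obtain two points
$$
\psi_1=\chi^j\varepsilon\psi_0^a,\qquad \psi_2^*=\chi^{*j'}\varepsilon'\psi_0^{*b},\qquad a,b\in\ZZ_p^\times .
$$
Put $x=\log\psi_0$ and $y=\log\kappa_0$. The logarithms of $\psi_1,\psi_1^*,\psi_2,\psi_2^*$ are
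$$
ax,\qquad y-ax,\qquad bx+(1-b)y,\qquad b(y-x).
$$
So $\psi_1$ and $\psi_2$ are regular. Moreover the four characters are distinct, unless $\psi_1=\psi_2$.

We now use the two functional equations, Proposition \ref{prop:analytic}(4) and \ref{num:plucker}. They show that, for all $\bv$, both $\sF_\bv(\psi_1;\cdot)$ and $\sF_\bv(\psi_2;\cdot)$ are linearly dependent on $\sL_\bv(\psi;\cdot)$. This last form is non-zero, because $\sL(\psi)\neq0$. By Lemma \ref{lm:enlarge}(2) we must have $\psi_1=\psi_2$.

Now $\psi_1/\psi$ factors through the field cut out by $\chi$ and $\psi_0$. On the other hand $\psi_2/\psi=\psi^*/\psi_2^*$ factors through the field cut out by $\chi^*$ and $\psi_0^*$. These fields are linearly disjoint. Hence $\psi_1=\psi$.
\end{proof}

\subsection{The two divisibilities}

\begin{thm}\label{thm:IMC}
Let $\chi$ be a character of order prime to $p$, such that the fields cut out by $\chi$ and $\omega\chi^{-1}$ are linearly disjoint over $L$. Then $\mathcal X_\chi$ is a torsion $\Lambda$-module, and $\sL_\chi$ generates its characteristic ideal in $R[[\Gamma]]$.
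\end{thm}
\begin{proof}
By the hypothesis, the order of $\chi$ divides that of $\omega$. So we are in the setting of \ref{num:setting}. By faithful flatness we can work in the factorial ring $\Lambda^*$.

\emph{Primitivity.} For each character $\chi'$ of $\Delta$, Lemma \ref{lm:enlarge} gives a split set with $\sF_{\chi',\bv}\neq0$. Only finitely many primes of height one of $\Lambda$ divide all its coefficients. Each of them, including $(p)$, is contained in the kernel of a regular point. Enlarge $\bv$ so that it is good at these points. We obtain a split set $\bv$ for which all the forms $\sF_{\chi',\bv}$ are \emph{primitive}: their coefficients have no common divisor in $\Lambda$, hence none in $\Lambda^*$.

\emph{The first divisibility.} By Theorem \ref{thm:proportional}, we have $\sL_{\chi,\bv}=\delta\,\sF_{\chi,\bv}$ for some $\delta$ in the field of fractions of $\Lambda^*$. By Proposition \ref{prop:analytic}(2) and primitivity, $w\delta\in\Lambda^*$. Setting $\lambda_v=\ord_v$ for all $v$ gives $\sL_\chi=\delta\,\sF_\chi$, up to a unit. In particular $\sF_\chi\neq0$, so $\mathcal X_\chi$ is torsion. It remains to show that $\delta$ is a unit.

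\emph{The case $\chi=1$.} Write $\delta=\pi^e\delta_0$, where $\pi$ is a uniformizer of $R^*$ and $\delta_0\in\Lambda^*$ is not divisible by $\pi$. The surjections $\ell:\Gamma\to\ZZ_p$ under which $\delta_0$ stays non-zero modulo $\pi$ form an open set. It is non-empty, as one sees with $\ell=(1,p^k,p^{2k},\dots)$ for $k$ large. So it contains a line on which $\sF_\chi$ is non-zero.

By Proposition \ref{prop:torsion} with $\bv=\emptyset$, the product $\prod_{\theta\in\Theta_n}\delta(\theta)$ is a unit for all large $n$. By the Weierstrass preparation theorem its valuation is $e\,v_p(\pi)(p^n-p^{n-1})+\lambda_0$, where $\lambda_0$ is the Weierstrass degree of $\delta_0$ on the line. So $e=\lambda_0=0$, and $\delta$ is a unit.

\emph{The case $\chi\neq1$.} The hypothesis forces $\omega\neq1$, so $p\nmid w$. All the forms $\sL_{\chi^j,\bv}$ therefore have coefficients in $\Lambda^*$. Apply the previous case and Theorem \ref{thm:proportional} to $L(\chi)$, and use the factorization of both forms. Up to a unit,
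$$
\prod_j\sL_{\chi^j,\bv}=\prod_j\sF_{\chi^j,\bv}.
$$
By Gauss's lemma the right-hand side is primitive. Hence so is $\sL_{\chi,\bv}$, and $\delta$ is a unit.
\end{proof}

\begin{cor}\label{cor:selmer}
Let $\psi$ be a regular point of characteristic zero, whose restriction $\chi$ to $\Delta$ satisfies the hypothesis of the theorem. Then $\sL(\psi)\neq0$ if and only if $\Sel^\emptyset(\psi)=0$.
\end{cor}
\begin{proof}
By the theorem $\sL(\psi)\neq0$ if and only if $\sF(\psi)\neq0$. Now apply \ref{num:plucker}.
\end{proof}

\subsection{Abelian varieties}

\begin{thm}\label{thm:CW}
Let $A$ be an abelian variety over a number field $L$, and $F\subset\End_L(A)\otimes\QQ$ a field of degree $2\dim A$. Let $p$ be an odd prime which splits completely in $F$, is unramified in $L$, and above which $A$ has good reduction. Then $L(A,1)\neq0$ if and only if $\Sel_{p^\infty}(A/L)$ is finite.

The same holds for an elliptic curve over $L$ whose geometric endomorphism algebra is an imaginary quadratic field $F$.
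\end{thm}
\begin{proof}
By the main theorem of complex multiplication \cite[\S7]{ST}, $V_pA$ is the sum of characters $\psi_\iota=\rho_\iota N^{-1}$, indexed by the embeddings $\iota:F\to\QQ_p$, and $L(A,s)=\prod_\iota L(\rho_\iota,s)$. Each $\psi_\iota$ has values in $\ZZ_p^\times$. It has weight $1$ for a set $\Sigma$ lifted from a CM type of the reflex field, which is contained in $L$. The prime $p$ splits completely in the reflex field, so this type is ordinary.

Fix $\psi=\psi_\iota$. Its pro-$p$ part factors through $L^\Sigma$. Let $\chi$ be its part of order prime to $p$. By good reduction, $\psi$ is unramified at $\Sb$ and $\psi^*$ is unramified at $\Sp$. Since $p$ is unramified in $L$, the field cut out by $\chi$ is totally ramified at $\Sp$, while the field cut out by $\chi^*$ is unramified there. So they are linearly disjoint.

Since $\rho_\iota(v)$ has absolute value $q_v^{1/2}$, the point $\psi$ is regular, and none of the local factors in Theorem \ref{thm:interpolation} vanishes. Thus $\sL(\psi)\neq0$ if and only if $L(\rho_\iota^{-1},0)=L(\bar\rho_\iota,1)$ is non-zero.

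The Bloch--Kato local condition for $\psi$ is the whole of $H^1$ at $\Sp$, and is zero at all other primes. So $H^1_f(L,\psi)=\Sel^\emptyset(\psi)$. By Corollary \ref{cor:selmer}, $L(A,1)\neq0$ if and only if $H^1_f(L,V_pA)=0$. This means that $\Sel_{p^\infty}(A/L)$ is finite.

For an elliptic curve with $F\not\subset L$, the twist by $FL/L$ is isogenous to the curve. So passing to $FL$ squares the $L$-function and doubles the corank of the Selmer group. We are reduced to the first case.
\end{proof}

\begin{rem}
There are infinitely many primes $p$ as in the theorem. So $L(A,1)\neq0$ implies that $A(L)$ is finite, and that the $p$-primary part of the Tate--Shafarevich group is finite for all such $p$. For an elliptic curve, this covers all odd primes of good ordinary reduction which are unramified in $L$.
\end{rem}

\begin{thebibliography}{BHTY}

\bibitem[Art]{Art} N.~Arthaud, \emph{On Birch and Swinnerton-Dyer's conjecture for elliptic curves with complex multiplication, I}, Compositio Math. 37 (1978).

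\bibitem[Bes]{Bes} A.~Besser, \emph{Syntomic regulators and $p$-adic integration I: rigid syntomic regulators}, Israel J. Math. 120 (2000).

\bibitem[BH]{BH} A.~Betina, M.-L.~Hsieh, \emph{CM congruence and trivial zeros of the Katz $p$-adic $L$-functions for CM fields}, arXiv:2202.07286.

\bibitem[BHTY]{BHTY} A.~Burungale, W.~He, Y.~Tian, X.~Ye, \emph{Mod $\ell$ non-vanishing of self-dual Hecke $L$-values over CM fields and applications}, arXiv:2508.19706.

\bibitem[BS]{BS} K.~B\"uy\"ukboduk, R.~Sakamoto, \emph{On the non-critical exceptional zeros of Katz $p$-adic $L$-functions for CM fields}, arXiv:1904.01644.

\bibitem[Col]{Col} P.~Colmez, \emph{R\'esidu en $s=1$ des fonctions z\^eta $p$-adiques}, Invent. Math. 91 (1988).

\bibitem[CW]{CW} J.~Coates, A.~Wiles, \emph{On the conjecture of Birch and Swinnerton-Dyer}, Invent. Math. 39 (1977).

\bibitem[DM]{DM} F.~D\'eglise, N.~Mazzari, \emph{The rigid syntomic ring spectrum}, J. Inst. Math. Jussieu 14 (2015).

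\bibitem[DS]{DS} S.~Dasgupta, M.~Spie\ss, \emph{Partial zeta values, Gross's tower of fields conjecture, and Gross--Stark units}, J. Eur. Math. Soc. 20 (2018).

\bibitem[Gro]{Gro} B.~Gross, \emph{On the values of abelian $L$-functions at $s=0$}, J. Fac. Sci. Univ. Tokyo 35 (1988).

\bibitem[Hs]{Hs} M.-L.~Hsieh, \emph{Eisenstein congruence on unitary groups and Iwasawa main conjectures for CM fields}, J. Amer. Math. Soc. 27 (2014).

\bibitem[HT]{HT} H.~Hida, J.~Tilouine, \emph{On the anticyclotomic main conjecture for CM fields}, Invent. Math. 117 (1994).

\bibitem[Kat]{Katz} N.~Katz, \emph{$p$-adic $L$-functions for CM fields}, Invent. Math. 49 (1978).

\bibitem[KS]{KS} G.~Kings, J.~Sprang, \emph{Eisenstein--Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation}, arXiv:1912.03657.

\bibitem[Kur]{Kur} M.~Kurihara, \emph{Refined Iwasawa theory and Kolyvagin systems of Gauss sum type}, Proc. London Math. Soc. 104 (2012).

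\bibitem[Mon]{Mon} P.~Monsky, \emph{On $p$-adic power series}, Math. Ann. 255 (1981).

\bibitem[MR]{MR} B.~Mazur, K.~Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. 168 (2004).

\bibitem[Nek]{Nek} J.~Nekov\'a\v r, \emph{Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two}, Canad. J. Math. 64 (2012).

\bibitem[NSW]{NSW} J.~Neukirch, A.~Schmidt, K.~Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[PR]{PR} B.~Perrin-Riou, \emph{Fonctions $L$ $p$-adiques des repr\'esentations $p$-adiques}, Ast\'erisque 229 (1995).

\bibitem[Rub]{Rub} K.~Rubin, \emph{The ``main conjectures'' of Iwasawa theory for imaginary quadratic fields}, Invent. Math. 103 (1991).

\bibitem[Spi]{Spi} M.~Spie\ss, \emph{On special zeros of $p$-adic $L$-functions of Hilbert modular forms}, Invent. Math. 196 (2014).

\bibitem[ST]{ST} J.-P.~Serre, J.~Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. 88 (1968).

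\bibitem[Swe]{Swe} N.~Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.

\bibitem[Tat]{Tate} J.~Tate, \emph{Number theoretic background}, Proc. Sympos. Pure Math. 33, part 2 (1979).

\bibitem[Wil]{Wil} A.~Wiles, \emph{The Iwasawa conjecture for totally real fields}, Ann. of Math. 131 (1990).

\end{thebibliography}

\end{document}
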